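# Spanners in Dynamic Streams: Two Passes Suffice and One Does Not

Claude

*Autonomous unpublished manuscript*

## Abstract

In a dynamic stream, the edges of an $n$-node graph are inserted and deleted, and an algorithm with little memory reads the updates a few times. We study the stretch of the spanners that such an algorithm can compute. Offline, $O(n^{1+1/k})$ edges suffice for stretch $2k-1$. In $\tilde O(n^{1+1/k})$ space, previous dynamic streaming algorithms need a number of passes that grows with $k$ to reach stretch $O(k)$, and the best stretch in two passes is $2^{k/2+O(1)}$. Filtser, Kapralov and Nouri (SODA 2021) left the tradeoff between passes, stretch and space open.

Our main result is a **two-pass** algorithm with stretch $3k-1$ and space $\tilde O(n^{1+1/k})$. This stretch is optimal up to a constant factor for any number of passes. With $p$ passes it improves to $(2+2/p)k+5$.

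We also show that the second pass is needed. On multigraphs with polynomially bounded multiplicities, **every** linear sketch with stretch $t=O(n^{1/3})$ has $\Omega(n^2/t^3)$ bits. So does every one-pass algorithm that works on streams of unrestricted length. Polynomial lower bounds on the stretch were previously known only for restricted families of sketches.

The algorithms rest on two tools: *landmark overlays*, similar to those in Nanongkai's distributed shortest-path algorithms, and *filtering on an overlay*.

## 1 Introduction

It is natural to ask how much harder a graph problem becomes when edges can be deleted as well as inserted. For many streaming problems the answer is "hardly at all". Following Ahn, Guha and McGregor [AGM12], we know how to maintain spanning forests and sparsifiers under deletions in one pass and near-linear space.

Distances have been an exception. Without deletions, the greedy algorithm [ADDJS93] finds a $(2k-1)$-spanner with $O(n^{1+1/k})$ edges in one pass. With deletions, known algorithms grow clusters step by step. They either spend a pass on every step or let the cluster radii grow geometrically. Filtser, Kapralov and Nouri [FKN21] improved these tradeoffs and asked for the optimal one.

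This paper determines the optimal stretch, up to a constant factor, for every number of passes from two upward. It also shows that one pass is polynomially worse.

### 1.1 The Model

The node set $V$ has size $n$. Each update adds or removes one copy of a pair of nodes, and no multiplicity ever becomes negative. Let $x\in\mathbb Z^{\binom V2}$ be the vector of final multiplicities. We assume that its entries are at most $n^7$; any fixed polynomial would do for the algorithms. The input graph $G$ consists of the pairs with $x_f>0$, and degrees count distinct neighbors. The length of the stream is not restricted.

Space is measured in bits and includes all counters. We write $\tilde O$ and $\tilde\Omega$ to hide $\mathrm{poly}\log n$ factors. *With high probability* (w.h.p.) means with probability $1-n^{-a}$ for an arbitrarily large constant $a$.

A *linear sketch of $s$ bits* is a randomly chosen homomorphism $A:\mathbb Z^{\binom V2}\to\Gamma$, where $\Gamma$ is an abelian group with $|\Gamma|\le 2^s$. It comes with an arbitrary decoder that sees $A$ and $Ax$. For example, $m$ integer measurements with polynomially bounded coefficients form a linear sketch of $O(m\log n)$ bits.

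### 1.2 Problems & Definitions

**Definition 1.1 (Spanners and open edges).** For a subgraph $H$ of $G$, an edge $uv$ of $G$ is *$t$-open* if $\mathrm{dist}_H(u,v)>t$. Let $U_t(H)$ be the set of $t$-open edges. We call $H$ a *spanner of stretch $t$* if $U_t(H)=\emptyset$.

**Definition 1.2 (The $t$-gap problem).** A pair $u,v$ is revealed after the stream, with the promise that $\mathrm{dist}_G(u,v)$ is either $1$ or more than $t$. We must decide which, with probability at least $2/3$.

**Remark.** A spanner of stretch $t$ solves the $t$-gap problem. So does a $(t/3)$-approximation of the distance between two nodes fixed in advance: attach these two nodes to $u$ and $v$ at the end of the stream.

### 1.3 Our Results

Table 1 compares our bounds with previous ones.

| Passes | Reference | Stretch in $\tilde O(n^{1+1/k})$ space |
|---|---|---|
| $k$ | [AGM12] | $2k-1$ |
| $\lfloor k/2\rfloor+1$ | [FWY20] | $2k-1$ |
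| $O(\log k)$ | [FKN21, BDGMN21] | $O(k^{\log_2 3})$ |
| $p\ge2$ | **this paper** | $(2+2/p)k+5$ |
| 2 | [KW14] | $2^k$ |
| 2 | [FKN21] | $2^{k/2+O(1)}$ |
| 2 | **this paper** | $3k-1$ |
| 1 | [FKN21], simple graphs | $\tilde O(n^{\frac23(1-1/k)})$ |
| 1 | **this paper**, lower bound, multigraphs | $\tilde\Omega(n^{\frac13(1-1/k)})$ |

*Table 1: Spanners in dynamic streams.*

**Theorem 1.3 (Two passes).** For every integer $2\le k\le\log n$, there is a two-pass algorithm that uses $\tilde O(n^{1+1/k})$ space and w.h.p. outputs a spanner of stretch $6\lfloor k/2\rfloor-1\le 3k-1$.

There are graphs with $n^{1+\Omega(1/t)}$ edges and girth above $t+1$, and no proper subgraph of such a graph is a spanner of stretch $t$. So for $k\le\log n/\log\log n$, stretch $\Omega(k)$ is necessary in this space, whatever the number of passes. For constant $k$, Erdős's girth conjecture puts the limit at $2k-1$. Further passes approach this limit.

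**Theorem 1.4 (More passes).** Let $3\le k\le\log n$. In $\tilde O(n^{1+1/k})$ space we can w.h.p. compute

- (a) a spanner of stretch at most $(2+2/p)k+5$ in $p$ passes, for any $2\le p\le \log n$;
- (b) a spanner of stretch $2k-1$ in $O\!\left(1+\frac{\log n}{k\log\log n}\right)$ passes.

Both theorems extend to weighted graphs at the cost of adding $1$ to the stretch (Section 4.3). With a single pass, the picture changes.

**Theorem 1.5 (Lower bound for one pass).** There is a constant $c>0$ such that, for $1\le t\le cn^{1/3}$, each of the following needs at least $cn^2/t^3$ bits to solve the $t$-gap problem:

- (a) any linear sketch;
- (b) any linear sketch over $\mathbb F_2$, even if the input is a simple graph;
- (c) any one-pass algorithm.

In particular, constant stretch needs $\Omega(n^2)$ bits. Parts (a) and (c) use multigraphs, and part (c) also uses very long streams. We do not prove the bound for arbitrary algorithms on simple graphs.

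Setting $k=\lceil\log n/\log\log n\rceil$ gives the following.

**Corollary 1.6 (Near-linear space).** In $\tilde O(n)$ space, the best stretch of a spanner is $\tilde\Omega(n^{1/3})$ with one pass, and $\Theta(\log n/\log\log n)$ with any larger number of passes.

### 1.4 Related Work

**Landmarks and Overlays.** Landmark overlays also appear in Nanongkai's work on distributed shortest paths [Nan14], which does not consider streams or the construction of spanners. There, every node reports only a few edges. A node whose neighborhood is too large to report is close to a random *landmark*, and the expensive work is done on the small *overlay* network of landmarks. We use a similar division of labor. Random landmarks go back at least to [UY91], and grouping nodes by degree to [DHZ00].

**Parallel Spanner Algorithms.** The closest algorithms are for the congested clique and for massively parallel computation. Dory, Fischer, Khoury and Leitersdorf [DFKL21] contract stars separately for each degree class and obtain stretch $O(k)$ in constantly many rounds. Fischer, Horowitz and Oshman [FHO22] subsample the contracted graphs, so that a single machine of near-linear memory suffices.

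Thus the combination of contraction and sampling is not ours, and their method can probably be adapted to some constant number of passes. We add that the sample can be drawn *before* any degree or cluster is known, which gives two passes. The constant $3$ and the tradeoff in Theorem 1.4 are also new.

**Filtering.** Solving a sample and discarding the edges that it settles is the method of [KKT95, LMSV11]. Sampling a few edges per node is analyzed for connectivity in [HKTZZ19]. Assadi, Hoppenworth and Sundaresan [AHS25] use repeated sampling to $(1+\epsilon)$-approximate single-source distances in $O(k^2/\epsilon)$ passes. They also prove a lower bound showing that $O(1)$ passes and approximation $t$ require $n^{1+\Omega(1/t)}$ space, even for one distance and without deletions.

**Lower Bounds.** It is conjectured in [FKN21] that their one-pass tradeoff, space $\tilde O(n^2/t^{3/2})$, is close to optimal. This was confirmed for random Gaussian sketches [AKY23], and for sketches of weighted graphs in which each measurement involves the edges of a single node [CKL22]. Those bounds have a better exponent than ours. To our knowledge, Theorem 1.5 is the first polynomial bound on the stretch that puts no restriction on the sketch.

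Our hard instance, a chain of dense layers with one long edge, follows these papers. The analysis is new and is independent of [Nan14]. The step from sketches to general algorithms is due to [LNW14, AHLW16].

## 2 Overview

### 2.1 Tool 1: Landmark Overlays (Details in Section 3.1)

Suppose that all degrees are about $\Delta$. If we choose $\tilde O(n/\Delta)$ random landmarks, then every node $v$ is adjacent to some landmark $\pi(v)$. An edge $uv$ yields an overlay edge $\pi(u)\pi(v)$, which stands for a walk of length three in $G$. The overlay has about $\Delta$ times fewer nodes than $G$.

### 2.2 Tool 2: Filtering on an Overlay (Details in Section 3.2)

Suppose that we sample edges at rate $\rho$ and run the greedy spanner algorithm on the sample. If greedy can accept at most $g$ edges, then about $g/\rho$ edges of the whole graph remain open. Otherwise greedy would have met, and accepted, more than $g$ of them.

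Applied to $G$ itself, this bound is weak. A budget of $q$ edges per node gives $\rho=q/\Delta$, so we lose a factor of $\Delta$.

### 2.3 Sketches of the Algorithms and the Lower Bound

**Two Passes (details in Section 4).** On the overlay, greedy with stretch $2r-1$ accepts only about $(n/\Delta)^{1+1/r}$ edges. The two factors of $\Delta$ cancel, and about $n^{1+1/r}/q$ edges remain open. For $q\approx n^{1/(2r)}$, the second pass can store all of them. The stretch in $G$ is $6r-1$.

The samples do not depend on the overlay, so one pass collects both. In fact the degree classes and the greedy algorithm appear only in the analysis.

**Lower Bound (details in Section 5).** We give random multiplicities to the edges of a long chain of cliques. We then ask whether a node $u$ at one end is adjacent to a node at the other end. Think of the characters of $\Gamma$ as the tests available to the decoder. Only characters that are nearly trivial on the chain survive the random multiplicities.

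A small sketch has few surviving patterns on the pairs between $u$ and any one clique. Hence no pattern can tell one random half of that clique from the other. Being nearly trivial on the pairs at $u$ therefore spreads from each layer to the next, all the way to the far end.

## 3 Main Tools

We use two standard facts. Below, $C$ denotes a sufficiently large constant.

**Fact 3.1 ($\ell_0$-sampling [JST11]).** Let $y$ be an integer vector whose dimension and entries are polynomially bounded. There is a linear sketch of $\mathrm{poly}\log n$ bits that returns a uniformly random nonzero coordinate of $y$, or reports that $y=0$. Its output distribution has total variation error $n^{-a}$, for any desired constant $a$.

The counters can be kept modulo a polynomially large number, so only the final vector must be bounded. Thus one pass can sample a uniform edge of $G$ from any set of pairs that is fixed before the pass. We treat these samples as exactly uniform and absorb the error into the failure probability.

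**Fact 3.2 (Moore bound; see [ADDJS93]).** A graph on $N$ nodes with no cycle of length at most $2r$ has at most $2N^{1+1/r}$ edges.

### 3.1 Landmark Overlays

For $0\le j\le\log_2 n$, let $R_j$ contain each node independently with probability $\min(1,\,C\ln n/2^j)$.

**Lemma 3.3 (Finding landmarks).** One pass and $\tilde O(n)$ space suffice to achieve the following w.h.p. for all $j$. We have $|R_j|\le 2Cn\ln n/2^j$, and for every node $v$ of degree at least $2^j$ we find a neighbor $\pi_j(v)\in R_j$.

*Proof.* The size bound follows from Chernoff's bound, since $n/2^j\ge1$. A node of degree at least $2^j$ has no neighbor in $R_j$ with probability at most $n^{-C}$. For each $v$ and $j$, we run one sampler on the pairs between $v$ and $R_j$. ∎

### 3.2 Filtering on an Overlay

**Lemma 3.4 (Filtering).** Let $F$ be a set of edges, and let $\pi$ map their endpoints to a set of $N$ nodes. Let $Q_1,Q_2,\dots$ be nonempty sets of at most $\Delta$ edges each, whose union contains $F$. Draw $T$ independent uniform samples from each $Q_i$. Form the overlay graph that has an edge $\pi(a)\pi(b)$ for every sampled $ab\in F$.

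Then, for any fixed integer $r\ge1$, w.h.p. all but
$$O\!\left(\frac{\Delta\,(N^{1+1/r}+\log n)}{T}\right)$$
edges $uv\in F$ have $\pi(u)$ and $\pi(v)$ within distance $2r-1$ in the overlay graph.

*Proof.* Reveal the samples one at a time while building a graph $K$ on the $N$ nodes, starting with no edges. Call $uv\in F$ *far* if $\mathrm{dist}_K(\pi(u),\pi(v))>2r-1$. When a sample is a far edge $uv$, add $\pi(u)\pi(v)$ to $K$. This never creates a cycle of length at most $2r$. By Fact 3.2 there are at most $2N^{1+1/r}$ additions.

Let $I_i$ indicate that the $i$-th sample causes an addition, and let $p_i$ be the probability of this given the earlier samples. Then
$$\mathbb E[e^{-I_i}\mid\text{earlier samples}]=1-(1-1/e)p_i\le e^{-p_i/2}.$$
So $\exp(\sum_i p_i/2-\sum_i I_i)$ has expectation at most $1$. By Markov's inequality, with probability at least $1-n^{-C}$,
$$\sum_i p_i\le 4N^{1+1/r}+2C\ln n. \tag{1}$$

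Let $U$ be the set of edges that are far at the end. These edges were far throughout. So each sample from a set $Q$ had $p_i\ge|U\cap Q|/\Delta$, and therefore $\sum_i p_i\ge T|U|/\Delta$. Together with (1), this bounds $|U|$. Finally, $K$ is a subgraph of the overlay graph. ∎

## 4 Algorithms

All our results come from Algorithm 1 with different parameters. In every pass after the first, $H$ stays fixed until the pass ends. We can therefore test whether an updated pair is at distance more than $t$ in $H$, and sample from $U_t(H)$ by Fact 3.1.

> **Algorithm 1: Spanner$(t,q,p)$**
>
> **Input:** a dynamic stream, a stretch $t$, a budget $1\le q\le n$, and a number of passes $2\le p=O(\log n)$.
>
> **Output:** a subgraph $H$.
>
> 1. *First pass.* Find the edges $v\pi_j(v)$ of Lemma 3.3. Independently, sample $T=\lceil 2Cq\ln n\rceil$ uniform incident edges at every node. Let $H$ consist of all these edges.
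> 2. *Each of the $p-2$ middle passes.* Sample $\lceil Cnq\rceil$ uniform edges from $U_t(H)$ and add them to $H$.
> 3. *Last pass.* Sample $\lceil nq\log^4 n\rceil$ uniform edges from $U_t(H)$ and add them to $H$.

The algorithm uses $\tilde O(nq)$ space.

### 4.1 The First Pass

**Theorem 4.1 (Main result of Section 4.1: few edges stay open).** Let $r\ge1$ be an integer with $6r-1\le t$. After the first pass, w.h.p.
$$|U_t(H)|=O\!\left(n\log^2 n\cdot\frac{(n/q)^{1/r}}{q}\right).$$

*Proof.* Let $E_j$ be the set of edges whose endpoint of smaller degree has degree in $[2^j,2^{j+1})$. We consider two cases.

Suppose that $2^j<q$. Each edge of $E_j$ has an endpoint of degree less than $2q$. That endpoint fails to sample the edge with probability at most $(1-1/(2q))^T\le n^{-C}$. So w.h.p. $E_j\subseteq H$.

Now suppose that $2^j\ge q$. Condition on the landmarks and on $\pi_j$, which are independent of the other samples. By Lemma 3.3, $\pi_j$ is defined on both endpoints of every edge in $E_j$. We apply Lemma 3.4 with $F=E_j$, $\pi=\pi_j$ and $\Delta=2^{j+1}$. The sets $Q_i$ are the sets of edges incident to the nodes with degree in $[2^j,2^{j+1})$. Since $N=|R_j|=O(n\log n/2^j)$ and $2^j\ge q$,
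$$\Delta N^{1+1/r}=O\!\left(n\log^2 n\cdot (n/q)^{1/r}\right).$$
The term $\Delta\log n$ obeys the same bound. Dividing by $T$ shows that $E_j$ has $O(n\log n\cdot(n/q)^{1/r}/q)$ exceptional edges.

Let $uv\in E_j$ be any other edge. Then $\pi_j(u)$ and $\pi_j(v)$ are joined by at most $2r-1$ overlay edges. Each of these comes from a sampled edge $ab$ and corresponds to the walk $\pi_j(a),a,b,\pi_j(b)$ in $H$. Therefore
$$\mathrm{dist}_H(u,v)\le 1+3(2r-1)+1=6r-1\le t.$$
Summing over the $O(\log n)$ values of $j$ completes the proof. ∎

### 4.2 The Later Passes

**Lemma 4.2 (Progress in later passes).** The following hold w.h.p.

- (i) If $\kappa$ is a positive integer with $2\kappa-1\le t$, then each middle pass multiplies $|U_t(H)|$ by at most $n^{1/\kappa}/q$.
- (ii) If $|U_t(H)|=O(nq\log^2 n)$ before the last pass, then the output is a spanner of stretch $t$.

*Proof.* For (i), apply Lemma 3.4 with $F=Q_1=U_t(H)$, the identity map $\pi$, $N=n$ and $r=\kappa$. The number of edges left open is $O(|U_t(H)|\,n^{1+1/\kappa}/(Cnq))$, where the hidden constant depends only on the desired failure probability. This gives the claim for large $C$.

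For (ii), each open edge is missed by all samples with probability $e^{-\Omega(\log^2 n)}$. So all open edges are added to $H$. ∎

### 4.3 Putting Everything Together (Proofs of Theorems 1.3 and 1.4)

*Proof of Theorem 1.3.* Take $r=\lfloor k/2\rfloor$, $t=6r-1$, $p=2$ and $q=n^{1/(2r+1)}\le n^{1/k}$. Then $(n/q)^{1/r}=q^2$. By Theorem 4.1, the first pass leaves $O(nq\log^2 n)$ open edges, and Lemma 4.2(ii) applies. ∎

*Proof of Theorem 1.4.* For (a), take $q=n^{1/k}$, $r=\lceil(1+1/p)k/3\rceil$ and $t=6r-1\le(2+2/p)k+5$. Use Theorem 4.1, and then Lemma 4.2(i) with $\kappa=3r$. The number of open edges before the last pass is at most
$$O(n\log^2 n)\cdot\frac{n^{1/r}}{q}\left(\frac{n^{1/(3r)}}{q}\right)^{p-2}=O(n\log^2 n)\cdot\frac{n^{(p+1)/(3r)}}{q^{p-1}}.$$
This is $O(nq\log^2 n)$, because $(p+1)/(3r)\le p/k$.

For (b), take $t=2k-1$, $q=n^{1/k}\log n$ and $r=\lfloor k/3\rfloor\ge k/5$. The first pass leaves $O(n^{1+5/k}\log^2 n)$ open edges. By Lemma 4.2(i) with $\kappa=k$, each middle pass divides their number by $\log n$. So $\lceil 5\log n/(k\log\log n)\rceil$ middle passes suffice. ∎

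**Weighted graphs.** Suppose that each update also names an integer length in $[1,\mathrm{poly}(n)]$, and that each pair has at most one length in the final graph. Group the edges by rounding their lengths up to powers of $1+1/t$. Run Algorithm 1 on all groups in parallel, with the samplers' coordinates indexed by pair and length.

Every edge is then spanned by at most $t$ edges of its own group, so the stretch is at most $t(1+1/t)=t+1$. There are $O(t\log n)=O(\log^2 n)$ groups.

## 5 Lower Bound for One Pass (Proof of Theorem 1.5)

Let $c$ be a sufficiently small constant, and suppose that $1\le t\le cn^{1/3}$ and $s<cn^2/t^3$. In particular $n\ge c^{-3}$ is large. Set
$$M=\lceil t/2\rceil\le t,\qquad b_0=\lfloor n/(6M)\rfloor\ge n/(12M),\qquad \tau=n^{-2}.$$

### 5.1 The Hard Distribution

**Definition 5.1 (Layout).** Choose $b$ uniformly from $\{b_0,\dots,2b_0-1\}$. Then choose the following disjoint objects uniformly at random:

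- *layers* $V_1,\dots,V_{2M+1}$ of $b$ nodes each;
- *spare nodes* $z_1,\dots,z_{2M}$;
- a node $u$.

They fit, since $(2M+1)(b+1)\le n$. Let $W_i=V_i\cup V_{i+1}$. Let $B$ consist of all pairs inside some $W_i\cup\{z_i\}$, and all pairs between $u$ and $V_1$.

Let $X$ have independent uniform entries from $\{1,\dots,n^7\}$ on $B$, and zeros elsewhere. Choose $v\in V_{2M+1}$ uniformly, and let $X'=X+\mathbf 1_{uv}$.

Give $u$ height $0$, and give $z_i$ and the nodes of $V_i$ height $i$. The heights within a pair of $B$ differ by at most $1$. So $\mathrm{dist}(u,v)\ge 2M+1>t$ in $X$, whereas $\mathrm{dist}(u,v)=1$ in $X'$.

Fix any homomorphism $A$ into an abelian group $\Gamma$ with $|\Gamma|\le2^s$. We will show that $AX$ and $AX'$ are close in distribution.

The characters of $\Gamma$ form a multiplicative group of size $|\Gamma|$. For a character $\xi$ and a pair $f$, write $\xi(f)$ for the unit complex number $\xi(A\mathbf 1_f)$. For a set $F$ of pairs, define
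$$\mathrm{Bohr}(F,\rho)=\{\xi:\ |1-\xi(f)|\le\rho\ \text{ for all } f\in F\}.$$
This set always contains the trivial character.

### 5.2 Few Patterns on a Star

Order the nodes uniformly at random as $v_1,\dots,v_n$. Let $F_h$ be the set of pairs $v_av_{a'}$ with $a<a'\le h$ and $a\equiv a'\pmod M$. In other words, we grow $M$ disjoint cliques in round-robin order. For $0\le h<n$, define
$$D_h=\ln\frac{|\mathrm{Bohr}(F_h,(n-h)\tau)|}{|\mathrm{Bohr}(F_{h+1},(n-h-1)\tau)|},\qquad d_h=\mathbb E D_h.$$
The Bohr sets shrink as $h$ grows, and the sum of the $D_h$ telescopes. Hence
$$d_h\ge0\qquad\text{and}\qquad\sum_h d_h\le\ln|\Gamma|\le s. \tag{2}$$

**Lemma 5.2 (A small net of characters).** Let $W$ be the clique of $F_h$ that $v_{h+1}$ joins. There is a set $\mathcal N$ of at most $e^{D_h}$ characters, determined by $h$ and $(F_h,W,v_{h+1})$, with the following property. For every $\xi\in\mathrm{Bohr}(F_h,\tau)$, some $\xi'\in\mathcal N$ satisfies
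$$|\xi(v_{h+1}w)-\xi'(v_{h+1}w)|\le 2/n\qquad\text{for all }w\in W.$$

*Proof.* Let $\rho=(n-h-1)\tau\le1/n$, and let $S=F_{h+1}\setminus F_h$ be the set of pairs between $v_{h+1}$ and $W$. Take a maximal set $\mathcal N\subseteq\mathrm{Bohr}(F_h,\tau)$ in which any two characters differ by more than $2\rho$ on some pair of $S$. Maximality gives the stated property.

To bound $|\mathcal N|$, consider the translates $\xi\cdot\mathrm{Bohr}(F_{h+1},\rho)$ for $\xi\in\mathcal N$. Each member of a translate is within $\rho$ of its $\xi$ on every pair of $S$, so the translates are disjoint. They all lie in $\mathrm{Bohr}(F_h,\rho+\tau)$, because $|1-\xi\eta|\le|1-\xi|+|1-\eta|$ for unit complex numbers. Comparing sizes gives $|\mathcal N|\le e^{D_h}$. ∎

### 5.3 Propagation Along the Layers

For a layout and a character $\xi$, let
$$y_i(\xi)=\Big(\sum_{w\in V_i}|1-\xi(uw)|^2\Big)^{1/2},\qquad Y=\max_{\xi\in\mathrm{Bohr}(B,\tau)}\frac{y_{2M+1}(\xi)}{\sqrt b}.$$

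**Lemma 5.3 (Surviving characters are small on the last layer).** $\mathbb E\,Y\le1/20$.

*Proof.* Condition on $b$ and fix $1\le i\le 2M$. The $M$ sets $W_{i'}$ with $i'\equiv i\pmod 2$ are disjoint. Among these indices, take the clique on $W_{i'}\cup\{z_{i'}\}$ for each $i'<i$, and the clique on $W_{i'}$ for each $i'\ge i$. Let $F\subseteq B$ be the union of these cliques.

The triple $(F,W_i,u)$ has the same distribution as $(F_h,W,v_{h+1})$ for
$$h=h(i)=2bM+\lceil i/2\rceil-1.$$
Condition on this triple, and let $\mathcal N$ be its net from Lemma 5.2. Permuting the nodes of $W_i$ preserves the triple. So $(V_i,V_{i+1})$ is still a uniformly random split of $W_i$ into halves.

We generate the split by choosing a random perfect matching of $W_i$ and then orienting each matched pair by a fair coin. Fix $\xi'\in\mathcal N$. Let $g(w)=|1-\xi'(uw)|^2\in[0,4]$, and let $\Sigma=\sum_{w\in W_i}g(w)$. Given the matching,
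$$Z=y_{i+1}(\xi')^2-y_i(\xi')^2$$
is a sum of independent terms $\pm(g(w)-g(w'))$, one for each matched pair. The squares of these terms sum to at most $4\Sigma$.

If $\Sigma=0$, then $y_i(\xi')=y_{i+1}(\xi')=0$. Otherwise $\mathbb E\,e^{\lambda Z/\sqrt\Sigma}\le e^{2\lambda^2}$ for all real $\lambda$, and
$$|y_{i+1}(\xi')-y_i(\xi')|=\frac{|Z|}{y_i(\xi')+y_{i+1}(\xi')}\le\frac{|Z|}{\sqrt\Sigma}.$$
The standard bound on a maximum of sub-Gaussian variables gives
$$\mathbb E\max_{\xi'\in\mathcal N}|y_{i+1}(\xi')-y_i(\xi')|\le\sqrt{8\ln(2|\mathcal N|)}.$$

Every $\xi\in\mathrm{Bohr}(B,\tau)$ lies in $\mathrm{Bohr}(F,\tau)$. Replacing it by its net point changes each of $y_i$ and $y_{i+1}$ by at most $2\sqrt b/n$. Averaging over the triple and using Jensen's inequality, we get
$$\mathbb E\Big[\max_{\xi\in\mathrm{Bohr}(B,\tau)}\big(y_{i+1}(\xi)-y_i(\xi)\big)\ \Big|\ b\Big]\le\sqrt{8(d_{h(i)}+1)}+\frac{4\sqrt b}{n}. \tag{3}$$

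Since $B$ contains the pairs between $u$ and $V_1$, these characters satisfy $y_1(\xi)\le\tau\sqrt b$. Let $\sigma_b=\sum_{h=2bM}^{2bM+M-1}d_h$. Each index in this sum equals $h(i)$ for exactly two values of $i$. Summing (3) over $i$ and applying Cauchy–Schwarz gives
$$\mathbb E[Y\mid b]\le\tau+\frac{8M}{n}+\sqrt{\frac{32M(\sigma_b+M)}{b_0}}.$$

Different values of $b$ use disjoint ranges of $h$. So (2) implies $\mathbb E\sigma_b\le s/b_0$. Using Jensen's inequality once more, together with $b_0\ge n/(12M)$,
$$\mathbb E\,Y\le\tau+\frac{8M}n+\sqrt{32\Big(\frac{144M^3s}{n^2}+\frac{12M^3}{n}\Big)}\le\tau+\frac{8M}{n}+\sqrt{32(144c+12c^3)}.$$
This is at most $1/20$ when $c$ is small enough. ∎

### 5.4 The Long Edge Is Hidden

**Lemma 5.4 (Indistinguishability).** Given the layout and $v$, let $\delta$ be the total variation distance between $AX$ and $AX'$. Then $\mathbb E\delta\le1/10$.

*Proof.* Fix the layout, and let $P$ be the distribution of $AX$. For a pair $f$, define the Hellinger distance $\theta(f)\ge0$ by
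$$\theta(f)^2=\sum_{\gamma\in\Gamma}\Big(\sqrt{P(\gamma)}-\sqrt{P(\gamma-A\mathbf 1_f)}\Big)^2 .$$
By Cauchy–Schwarz, $\delta\le\theta(uv)$. Define
$$\mu(\xi)=\frac1{|\Gamma|}\Big|\sum_\gamma\sqrt{P(\gamma)}\,\overline{\xi(\gamma)}\Big|^2.$$
By Parseval's identity, $\mu$ is a probability distribution on the characters, and
$$\theta(f)^2=\mathbb E_{\xi\sim\mu}|1-\xi(f)|^2\qquad\text{for every pair } f. \tag{4}$$

For $f\in B$, the squared Hellinger distance between $X$ and $X+\mathbf 1_f$ is $2/n^7$. Applying $A$ cannot increase it, so $\theta(f)^2\le2/n^7$. By (4), Markov's inequality and a union bound over $B$,
$$\Pr_{\xi\sim\mu}[\xi\notin\mathrm{Bohr}(B,\tau)]\le\frac{n^2}{2}\cdot\frac{2}{n^7\tau^2}=\frac1n.$$

Now average (4) over the pairs $uv$ with $v\in V_{2M+1}$. This gives $\mathbb E_v\,\theta(uv)^2\le4/n+Y^2$, and so $\mathbb E_v\,\delta\le2/\sqrt n+Y$. The claim follows from Lemma 5.3. ∎

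*Proof of Theorem 1.5(a) and (b).* We rule out even success probability $0.6$. A sketch with this guarantee answers "distance $1$" with probability at least $0.6$ on $X'$, and at most $0.4$ on $X$. The hard distribution does not depend on the sketch, and Lemma 5.4 holds for every choice of $A$. So these two probabilities differ by at most $0.1$, a contradiction.

For (b), let the entries of $X$ on $B$ be uniform bits. Then $X$ and $X'$ are simple graphs, and the distance bounds still hold. Over $\mathbb F_2$ we have $\theta(f)=0$ for all $f\in B$, and the rest of the proof is unchanged. ∎

### 5.5 From Algorithms to Sketches

Theorem 1.5(c) follows from the proof above and the next lemma. The lemma is a version of the reduction of [LNW14, AHLW16], and we prove it for completeness.

**Lemma 5.5.** If a one-pass algorithm with $s$ bits of memory solves the $t$-gap problem, then a linear sketch of $s$ bits solves it with probability at least $0.6$.

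*Proof.* We allow the algorithm a free read-only random string, and we fix this string. There are at most $2^s$ memory states, and each update changes the state, possibly at random. Define any unspecified transitions arbitrarily.

Call a sequence of updates *null* if its net vector is zero. Write $\alpha\to\alpha'$ if some null sequence leads from state $\alpha$ to state $\alpha'$ with positive probability. This relation is reflexive and transitive. A *class* is a strongly connected component of it that cannot be left.

For a class $\mathcal C$ and an integer vector $x$, let $\mathcal C+x$ be a class that can be reached from $\mathcal C$ by a sequence with net vector $x$. Such a class exists, because we can apply $x$ and then a null sequence.

It is also unique. Suppose that states $\alpha_1$ and $\alpha_2$ lie in classes and are both reached in this way. From $\alpha_1$, a sequence with net vector $-x$ leads back into $\mathcal C$. From there, a sequence with net vector $x$ can reach $\alpha_2$. Hence $\alpha_1\to\alpha_2$, and the two classes coincide.

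Uniqueness gives $\mathcal C+0=\mathcal C$ and $(\mathcal C+x)+x'=\mathcal C+(x+x')$. Thus $\mathbb Z^{\binom V2}$ acts on the classes. Its quotient $\Gamma_{\mathcal C}$ by the stabilizer of $\mathcal C$ has at most $2^s$ elements, and the image of $x$ in $\Gamma_{\mathcal C}$ determines $\mathcal C+x$.

A *shuffle* consists of $R$ independent null sequences, each uniform among those of length at most $\ell$, including the empty one. For large $\ell$, one such sequence is a step of an aperiodic Markov chain whose possible transitions are exactly $\to$. For large $R$, a shuffle therefore takes any state to within total variation distance $0.01$ of a mixture of the stationary distributions of the classes it can reach. Choose $\ell$ and $R$ so that this holds for $99\%$ of the random strings.

Now give the algorithm the following stream:

1. Insert $\ell$ copies of every pair.
2. Shuffle.
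3. Insert $x$.
4. Shuffle again.
5. Delete $\ell$ copies of every pair.

No multiplicity becomes negative, and the final vector is $x$. Up to error $0.01$, the state after step 2 lies in a random class $\mathcal C$ that is independent of $x$. Up to a further error $0.01$, the state after step 4 has the stationary distribution of $\mathcal C+x$.

The sketch draws the random string and $\mathcal C$, and lets $A$ be the quotient map onto $\Gamma_{\mathcal C}$. The decoder samples a state from the stationary distribution of $\mathcal C+x$, simulates step 5, and answers as the algorithm would. It succeeds with probability at least $2/3-0.03>0.6$. ∎

## 6 Open Problems

The first question concerns the constant factor left by our algorithms.

**Problem 6.1.** Can stretch $2k-1$ be achieved in $\tilde O(n^{1+1/k})$ space with a constant number of passes, or even with two?

Outside $\mathbb F_2$, our lower bound needs large multiplicities to suppress characters. For nonlinear algorithms it also needs long streams.

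**Problem 6.2.** Does a polynomial lower bound on the stretch hold for all one-pass algorithms on streams of polynomial length in which the graph is always simple? Is the right space bound $n^2/t^{3/2}$, as conjectured in [FKN21]?
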